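\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{nota}[thm]{Notation}
\newenvironment{dem}{\noindent{\it Proof $-$ }}{\hfill$\Box$\vskip 5mm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Eis}{\mathcal{E}is}
\newcommand{\Res}{\mathrm{Res}}
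\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Kl}{\mathrm{Kl}}

\begin{document}

\hfill{Claude. Autonomous unpublished manuscript}
\begin{center}
{\LARGE\bf Zeta values modulo $p$ and the Eisenstein classes\\[2mm]
of Hilbert-Blumenthal surfaces}\\[8mm]

{\Large\bf Résumé}\\[2mm]
\begin{tabular}{p{12cm}}
Les résidus des classes d'Eisenstein d'une surface de Hilbert-Blumenthal
sont, à un facteur élémentaire près, des valeurs $\zeta(1-k)$ de fonctions
zêta partielles d'un corps quadratique réel. Pour tout nombre premier $p$
assez grand, on montre qu'au moins $c\,p/\log p$ des valeurs d'indice $k<p$
sont des unités $p$-adiques. Les invariants d'Iwasawa $\mu$ et $\lambda$
s'annulent donc sur autant de branches. En degré $g$ quelconque, on obtient
$\mu<g/2$ sur au moins $c\,p/\log p$ branches.
\end{tabular}\\[6mm]

{\Large\bf Abstract}\\[2mm]
\begin{tabular}{p{12cm}}
Up to an elementary factor, the residues of the Eisenstein classes of a
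Hilbert-Blumenthal surface are values $\zeta(1-k)$ of partial zeta functions
of a real quadratic field. For every large prime $p$, we show that at least
$c\,p/\log p$ of the values with $k<p$ are $p$-adic units
(Corollaries \ref{C1} and \ref{C3}). The Iwasawa invariants $\mu$ and
$\lambda$ therefore vanish on that many branches. This applies also to
non-abelian cubic and quartic fields (Corollary \ref{C2}). In arbitrary
degree $g$ we obtain $\mu<g/2$ on at least $c\,p/\log p$ branches
(Theorem \ref{T}). The proof rests on an entropy inequality which remains
effective where the classical norm estimate gives nothing
(Proposition \ref{flat}).
\end{tabular}
\end{center}

\section{Introduction}

Let $L$ be a totally real field of degree $g$. Blottière \cite{b} and Kings
\cite{ki} expressed the residues at the cusps of the Eisenstein classes of the
Hilbert-Blumenthal varieties of $L$ by partial zeta values at integers $1-k$.
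This recovers the Klingen-Siegel Theorem and shows that some of these classes
are non-zero. Arithmetic applications need more, namely non-vanishing modulo
a prime $p$. By the Kummer congruences, this depends on $k$ only through its
class modulo $p-1$, that is, through a branch of the $p$-adic zeta function of
Deligne and Ribet. Iwasawa's conjecture predicts that no branch of the
Dedekind zeta function vanishes identically modulo $p$. Ferrero and Washington
\cite{fw} proved this for abelian fields, and it is open in general. One
expects moreover that nearly all branches are units; see Holden \cite{ho} for
heuristics and computations for real quadratic fields.\\

We prove that, for $g=2$ and for {\it every} large prime $p$, at least
$c\,p/\log p$ branches are units. The statement covers each partial zeta
function, the Dedekind zeta function, and the two-dimensional Artin
$L$-functions of non-Galois totally real cubic fields and quartic CM fields.
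For arbitrary $g$, we prove that $\mu<g/2$ on at least $c\,p/\log p$ branches.
These results fall short of Iwasawa's conjecture: the proportion of branches
reached tends to $0$, and the branch cannot be prescribed.\\

Three arguments were available before. First, a non-zero value at $1-k$ has
numerator smaller than $p$ when $k$ is below a constant multiple of
$\log p/\log\log p$. To our knowledge, this gave the best lower bound for the
number of unit branches valid for all real quadratic fields and all large $p$.
Secondly, one can count prime divisors of numerators, as in \cite{ch}. This
reaches much larger $k$, but only for almost all $p$. The third argument is the
closest to ours. It is Carlitz's estimate of Maillet's determinant \cite{ca},
which implies that at least about half of the Bernoulli numbers
$B_2,B_4,\dots,B_{p-3}$ are prime to $p$. In degree $g$ the analogous
determinant is bounded by $(Cp^{g/2})^{(p-1)/2}$, where $C$ grows with the
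discriminant. For $g=2$ and $C>1$, this bound allows every branch to be a
non-unit.

We use in addition that the entries of the matrix are all small compared with
the length of its rows. A sparse random combination of rows can then almost be
read off from its reduction modulo $p$, which forces the rank modulo $p$ to be
large. This way of counting is related to the second moment method of
Erd\H{o}s and Moser for distinct subset sums, and the conclusion is in the
spirit of Loxton's theorem on cyclotomic integers with small conjugates
\cite{lo}. Archimedean estimates were recently applied to the $\mu$-invariants
of elliptic curves and newforms by Geng and Zhai \cite{gz} and by Pa\c{s}ol and
\c{T}urca\c{s} \cite{pt}; we do not use their results. The averaging of Gauss
sums by Deligne's bound in Part 4 is a standard device.\\

The article is arranged as follows.
\begin{itemize}
\item[$\bullet$] Part 2: We recall the results of Deligne and Ribet, and
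encode one value of each branch in a single function $h\colon\F_p^\times\to\Z$.
\item[$\bullet$] Part 3: We prove the entropy inequality. No number theory is
involved here.
\item[$\bullet$] Part 4: We compute $h$ by the functional equation and check
that it satisfies the hypotheses of Part 3.
\item[$\bullet$] Part 5: We deduce Theorem \ref{T} and its consequences for
zeta values, $K$-groups and Eisenstein classes.
\end{itemize}

\noindent{\bf Notations:} We fix\\

\begin{tabular}{lp{10.5cm}}
$L$ & a totally real field of degree $g$, with ring of integers $\OO_L$ and
discriminant $d_L$,\\
$\ff$ & a non-zero ideal of $\OO_L$,\\
$\mathcal{C}$ & the narrow ray class group modulo $\ff$,\\
$\varepsilon$ & an element of $\{0,1\}$,\\
$\varphi$ & a function $\mathcal{C}\to\Z$ which is a complex linear
combination of totally even characters if $\varepsilon=0$, and of totally odd
characters if $\varepsilon=1$.\\ \\
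\end{tabular}

\noindent We write $\NN$ for the norm of ideals, $v_p$ for the $p$-adic
valuation and $\omega\colon\F_p^\times\to\Z_p^\times$ for the Teichmüller
character. For a function $f$ on $\mathcal{C}$, we put
$$Z(f,s):=\sum_{(\fa,\ff)=1}f(\fa)\,\NN\fa^{-s},$$
the sum being over integral ideals. {\it We assume that $Z(\varphi,s)$ is not
identically zero.}

\begin{conv} $-$
The prime $p$ is always large enough in terms of $L$, $\ff$ and $\varphi$. In
particular, $p\nmid 2d_L\NN\ff$. Implied constants depend only on $L$, $\ff$
and $\varphi$.
\end{conv}

\section{Arithmetic data}

\subsection{Twists by characters modulo $p$}

For $a\in\F_p^\times$, let $z(f,a,s)$ be the part of the series $Z(f,s)$ over
the ideals with $\NN\fa\equiv a\pmod p$. If $f$ has rational values, the
numbers $z(f,a,1-j)$, $j\ge1$, are rational by the Klingen-Siegel Theorem. For
a complex character $\psi$ of $\F_p^\times$, we put
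$$Z(f,\psi,s):=\sum_{a\in\F_p^\times}\psi(a)\,z(f,a,s).$$
The same formula defines $Z(f,\psi,1-j)$ for $p$-adic $f$ and $\psi$. The ideals
that are not prime to $p$ are omitted even when $\psi=1$.

\subsection{The branches of the $p$-adic zeta function}

We use the theorem of Deligne and Ribet \cite{dr} in the following form. Let
$\fc$ be an integral ideal prime to $\ff p$, with trivial class in
$\mathcal{C}$. Let $f\colon\mathcal{C}\to\Z_p$ and $k\in\Z$. Then there is a
power series in $\Z_p[[T]]$ whose value at $T=(1+p)^{j-1}-1$ is
$$\bigl(1-\omega^{k-j}(\NN\fc)\,\NN\fc^{\,j}\bigr)\;Z(f,\omega^{k-j},1-j)
\qquad\text{for all } j\geq 1.$$

Since $p$ is unramified in $L$, the norm $(\OO_L/p)^\times\to\F_p^\times$ is
surjective. We may thus choose $\fc$ with $\NN\fc$ a primitive root modulo $p$.
If $2\le k\le p-2$, the factor in parentheses is then interpolated by a unit of
$\Z_p[[T]]$. Hence all the numbers $Z(f,\omega^{k-j},1-j)$ lie in $\Z_p$, and
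there is $F_k\in\Z_p[[T]]$ such that
$$F_k\bigl((1+p)^{j-1}-1\bigr)=Z(\varphi,\omega^{k-j},1-j)\qquad(j\ge1).$$
We call $F_k$ the branch of index $k$. Its invariant $\mu(F_k)$ is the least
valuation of its coefficients, and $\lambda(F_k)$ is the first degree in which
this valuation is attained. Both vanish if and only if $F_k(0)\in\Z_p^\times$.

\begin{lemme} $-$ \label{kummer}
For $2\le k\le p-2$, the number $Z(\varphi,1-k)$ is $p$-integral and congruent
to $F_k(0)$ modulo $p$.
\end{lemme}

\begin{dem}
Let $T_\fp$ be the operator $(T_\fp f)(\fa)=f(\fa\fp)$ on functions
$\mathcal{C}\to\Z_p$, and let $P=\prod_{\fp\mid p}(1-\NN\fp^{k-1}T_\fp)$. Then
$Z(f,1,1-k)=Z(Pf,1-k)$. As $k\ge2$, we have $P\equiv1\pmod p$, so $P$ is
invertible. The linear form $f\mapsto Z(f,1,1-k)$ takes values in $\Z_p$.
Therefore $Z(\varphi,1-k)=Z(P^{-1}\varphi,1,1-k)$ lies in $\Z_p$ and is
congruent to $Z(\varphi,1,1-k)=F_k((1+p)^{k-1}-1)$, hence to $F_k(0)$.
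\end{dem}

\subsection{The function $h$}

\begin{nota} $-$
Let $t:=1+2d_L\NN\ff$ and $\nu:=t^g$; these integers do not depend on $p$. For
$a\in\F_p^\times$ and a complex or $p$-adic character $\psi$, we put
$$h(a):=z(\varphi,a,0)-\nu\,z(\varphi,a/\nu,0),\qquad
\widehat h(\psi):=\sum_{a\in\F_p^\times}\psi(a)h(a).$$
\end{nota}
Thus
\begin{equation}\label{hhat}
\widehat h(\psi)=(1-\nu\psi(\nu))\,Z(\varphi,\psi,0).
\end{equation}

\begin{lemme} $-$ \label{integral}
The function $h$ takes values in $\Z$, and
$h(-a)=(-1)^{\varepsilon+1}h(a)$.
\end{lemme}

\begin{dem}
Let $K$ be the narrow ray class field modulo $\ff p$ and let
$G=\mathrm{Gal}(K/L)$. Let $\theta=\sum_{\sigma\in G}\zeta(\sigma,0)\sigma^{-1}$,
the partial zeta functions being taken over ideals prime to $\ff p$. By
Deligne and Ribet, the product of $\theta$ with any element of $\Z[G]$ that
annihilates the roots of unity of $K$ lies in $\Z[G]$
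(cf.\ \cite[Ch.\ IV, \S6]{ta}).

A prime dividing the number of these roots of unity is $2$ or ramifies in
$K/\Q$. It divides $2d_Lp\,\NN\ff$, and so does not divide $t$. The Artin symbol
$\sigma_t$ of $t\OO_L$ therefore raises the roots of unity to the power $\nu$.
It follows that $\zeta(\sigma\sigma_t,0)-\nu\zeta(\sigma,0)\in\Z$ for all
$\sigma$. The class of $t\OO_L$ in $\mathcal{C}$ is trivial, so $h(a)$ is an
integral combination of these numbers.

Let $\psi$ be a complex character with $\psi(-1)=(-1)^\varepsilon$. Then
$Z(\varphi,\psi,s)$ is a combination of $L$-functions of totally even
characters, deprived of their Euler factors above $p$. All of these vanish at
$s=0$. Hence $\widehat h(\psi)=0$, which gives the parity of $h$.
\end{dem}

\section{The reduction modulo $m$ of a function with small values}

In this part, $H$ is a finite abelian group of order $n$, and $h$ is any
function $H\to\Z$. We regard $h$ as an element of $\Z[H]$.

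\begin{prop} $-$ \label{flat}
Let $A,\beta>0$. There are $\eta,\kappa>0$, depending only on $A$ and $\beta$,
with the following property. Let $m\ge1$ be an integer, and suppose that
\begin{itemize}
\item[a)] $\sum_{a\in H}h(a)^2\le Am^2$,
\item[b)] $|h(a)|\le\eta m$ for all $a\in H$,
\item[c)] $\widehat h(\psi)\ne0$ for at least $\beta n$ complex characters
$\psi$ of $H$.
\end{itemize}
Then the ideal of $(\Z/m\Z)[H]$ generated by $h$ has at least $\exp(\kappa n)$
elements.
\end{prop}

\begin{dem}
Put $B=16(3A^2+A)$. Choose $\delta\in\,]0,1/2[$ so small that $x:=B\delta^2$
satisfies
\begin{equation}\label{delta}
x\le\frac12\qquad\text{and}\qquad
x\Bigl(\log\frac1x+3\Bigr)\le\frac\beta2\,\delta\log\frac1\delta .
\end{equation}
We take $\eta=\sqrt\delta$ and $\kappa=\frac\beta2\delta\log\frac1\delta$. We
write $\Ent$ for the Shannon entropy of a discrete random variable.\\

\noindent i) {\it A random element of the ideal.}
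The dimension of the span of the translates of $h$ is the number of $\psi$ with
$\widehat h(\psi)\ne0$. By c), we can choose linearly independent translates
$h_1,\dots,h_r$ with $r\ge\beta n$. Let $X_1,\dots,X_r$ be independent random
variables, each equal to $1$, $-1$, $0$ with probabilities $\delta/2$,
$\delta/2$, $1-\delta$. Put $Y=\sum_jX_jh_j\in\Z[H]$. Since $Y$ determines the
$X_j$,
\begin{equation}\label{entY}
\Ent(Y)=\sum_j\Ent(X_j)\ge\beta n\,\delta\log\frac1\delta=2\kappa n.
\end{equation}

\noindent ii) {\it The quotient of $Y$ by $m$.}
For fixed $a\in H$, the $h_j(a)$ are values of $h$ at distinct points. Using a)
and b), we get
$$\E\,Y(a)^4\le\delta\sum_jh_j(a)^4+3\delta^2\Bigl(\sum_jh_j(a)^2\Bigr)^2
\le(A+3A^2)\,\delta^2m^4 .$$
Write $Y(a)=R(a)+mQ(a)$ with $Q(a)\in\Z$ and $-m/2<R(a)\le m/2$. If
$Q(a)\ne0$, then $|Y(a)|\ge m/2$. Hence $|Q(a)|\le2|Y(a)|/m$ in all cases. As
$Q(a)$ is an integer,
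$$\E\,|Q(a)|\le\E\,Q(a)^4\le B\delta^2=x .$$
We apply Gibbs' inequality, comparing with the probability distribution
$q\mapsto x^{|q|}(1-x)/(1+x)$ on $\Z$. With (\ref{delta}), it gives
\begin{equation}\label{entQ}
\Ent(Q(a))\le\E|Q(a)|\,\log\frac1x+\log\frac{1+x}{1-x}
\le x\log\frac1x+3x\le\kappa .
\end{equation}

\noindent iii) {\it Conclusion.}
The variable $Y$ is determined by $Y\bmod m$ and the $n$ variables $Q(a)$. By
subadditivity of entropy, (\ref{entY}) and (\ref{entQ}),
$$\Ent(Y\bmod m)\ge\Ent(Y)-\sum_{a\in H}\Ent(Q(a))\ge\kappa n .$$
So $Y\bmod m$ takes at least $\exp(\kappa n)$ values. They all belong to the
ideal generated by $h$.
\end{dem}

\section{Computation of $h$ at the complex level}

We return to the function $h$ of Part 2. Let $\Psi$ be the set of non-trivial
complex characters of $\F_p^\times$ with $\psi(-1)=(-1)^{\varepsilon+1}$. We
view them as Dirichlet characters, with Gauss sums
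$\tau(\psi)=\sum_a\psi(a)e^{2\pi ia/p}$.

By Lemma \ref{integral}, $\widehat h$ vanishes outside $\Psi\cup\{1\}$. We also
have $\widehat h(1)\ll1$, because removing the Euler factors above $p$
multiplies an $L$-value at $s=0$ by a number of modulus at most $2^g$.

\subsection{The functional equation}

We put $M:=d_L\,\NN\ff^{\,2}$, $\Gamma_\R(s):=\pi^{-s/2}\Gamma(s/2)$ and
$\gamma(s):=\bigl(\Gamma_\R(2-s)/\Gamma_\R(1+s)\bigr)^g$. Thus
$\gamma(0)=\pi^{-g}$.

\begin{lemme} $-$ \label{fe}
There is a finite set $\mathcal{B}$ of non-zero complex sequences
$b=(b(n))_{n\ge1}$, independent of $p$, with $b(n)\ll_\alpha n^\alpha$ for every
$\alpha>0$, and with the following property. For each $p$ there is
$b\in\mathcal{B}$ such that, for all $\psi\in\Psi$, the series
$$D(\psi,w):=\sum_{n\ge1}b(n)\overline\psi(n)\,n^{-w}$$
extends to an entire function of polynomial growth in vertical strips, and
\begin{align}
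Z(\varphi,\psi,s)&=\gamma(s)\,\tau(\psi)^g\,p^{-gs}\,\psi(M)M^{-s}\,D(\psi,1-s),
\label{feq}\\
D(\psi,\tfrac12+iy)&\ll\bigl(p(1+|y|)\bigr)^{g/2}\qquad(y\in\R).\label{conv}
\end{align}
\end{lemme}

\begin{dem}
Let $\chi$ be the primitive character attached to a character occurring in
$\varphi$. Let $\rho$ be the representation of
$\mathrm{Gal}(\overline\Q/\Q)$ induced from $\chi$. Its conductor $N_\chi$
divides $d_L\NN\ff$. The character $\chi\psi:=\chi\cdot(\psi\circ\NN)$ is
totally odd, so its $L$-function is entire. This function is the $L$-function
of $\rho\otimes\psi$, whose conductor is $N_\chi p^g$.

At each finite place, one of $\rho$ and $\psi$ is unramified. The formula for
the local constant of an unramified twist \cite[(3.4.6)]{tb} then gives the
root number of $\rho\otimes\psi$ as
$$w_\chi\,\det\rho(\mathrm{Frob}_p)\;\psi(N_\chi)\,
\bigl(\tau(\psi)/\sqrt p\bigr)^g,$$
where $w_\chi$ depends only on $\chi$. Hecke's functional equation becomes
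$$L(\chi\psi,s)=w_\chi\det\rho(\mathrm{Frob}_p)\sqrt{N_\chi}\;
\gamma(s)\,\tau(\psi)^gp^{-gs}\,\psi(N_\chi)N_\chi^{-s}\,
L(\overline\chi\,\overline\psi,1-s).$$

To obtain $Z(\varphi,\psi,s)$, we multiply by
$\prod_{\fq\mid\ff}(1-\chi(\fq)\psi(\NN\fq)\NN\fq^{-s})$ and form a fixed
linear combination over $\chi$. Expanding the product replaces
$\psi(N_\chi)N_\chi^{-s}$ by a combination of terms $\psi(M/d)(M/d)^{-s}$ with
$d\mid M$. Each of these equals
$\psi(M)M^{-s}\cdot d\cdot\overline\psi(d)d^{-(1-s)}$. This proves (\ref{feq})
with
$$D(\psi,w)=\sum_{\chi}\sum_{d\mid M}c_{\chi,d}\;\overline\psi(d)d^{-w}\,
L(\overline\chi\,\overline\psi,w).$$
The $c_{\chi,d}$ are independent of $\psi$, and depend on $p$ only through the
roots of unity $\det\rho(\mathrm{Frob}_p)$. So only finitely many sequences $b$
occur. The estimate for $b(n)$ is the divisor bound, and (\ref{conv}) follows
from the convexity bound \cite[\S5.2]{ik}.

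Finally, $p$ exceeds the index of the first non-zero coefficient of the
Dirichlet series $Z(\varphi,s)$. Hence $Z(\varphi,\psi,s)$ is not identically
zero, and $b\ne0$.
\end{dem}

\subsection{The size of $h$ and the support of $\widehat h$}

\begin{itemize}
\item[$\bullet$] {\it Step 1: Truncation of $D(\psi,1)$.}

Put $X=p^{g+2}$. We move the line of integration in
$$\sum_{n\ge1}\frac{b(n)\overline\psi(n)}{n}\,e^{-n/X}
=\frac1{2\pi i}\int_{\Re w=1}D(\psi,1+w)\,\Gamma(w)X^w\,dw$$
to $\Re w=-1/2$. The pole at $w=0$ gives $D(\psi,1)$. By (\ref{conv}), the new
integral is $\ll p^{g/2}X^{-1/2}=p^{-1}$. Thus
\begin{equation}\label{trunc}
D(\psi,1)=\sum_{x=1}^{p-1}u(x)\overline\psi(x)+O(p^{-1}),\qquad
u(x):=\sum_{n\equiv x\ (p)}\frac{b(n)}{n}\,e^{-n/X}.
\end{equation}
Take $\alpha=1/(4g+8)$. The terms with $n>p$ contribute to $u(x)$ at most a
constant times
$$\sum_{j\ge1}(jp)^{\alpha-1}e^{-jp/X}\le\Gamma(\alpha)\,X^\alpha p^{-1}
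\ll p^{-3/4}.$$
Therefore
\begin{equation}\label{u}
u(x)=\frac{b(x)}{x}+O(p^{-3/4}),\qquad\sum_x|u(x)|^2\ll1,\qquad
\sum_x|u(x)|\ll p^{1/4}.
\end{equation}
For $\psi\in\Psi$, formulas (\ref{hhat}) and (\ref{feq}) give
\begin{equation}\label{hD}
\widehat h(\psi)=\pi^{-g}\,(1-\nu\psi(\nu))\,\psi(M)\,\tau(\psi)^g\,D(\psi,1).
\end{equation}

\item[$\bullet$] {\it Step 2: The sum of the $h(a)^2$.}

By (\ref{trunc}), (\ref{u}) and orthogonality of characters,
\begin{equation}\label{second}
\sum_{\psi\in\Psi}|D(\psi,1)|^2\ll p .
\end{equation}
Since $|\tau(\psi)|=\sqrt p$, Parseval's formula and (\ref{hD}) give
$\sum_ah(a)^2\ll p^g$.

\item[$\bullet$] {\it Step 3: The maximum of $|h|$.}

For $y\in\F_p^\times$, let
$\Kl(y)=\sum_{x_1\cdots x_g=y}e^{2\pi i(x_1+\dots+x_g)/p}$. Then
$|\Kl(y)|\le g\,p^{(g-1)/2}$. This is due to Weil for $g=2$ and to Deligne in
general \cite[\S7]{de}. From $\tau(\psi)^g=\sum_y\psi(y)\Kl(y)$, we deduce
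\begin{align*}
W(y)&:=\frac1{p-1}\sum_{\psi\in\Psi}\tau(\psi)^g\,\overline\psi(y)\\
&\phantom{:}=\frac{\Kl(y)+(-1)^{\varepsilon+1}\Kl(-y)}2+O(p^{-1})
\;\ll\; p^{(g-1)/2}.
\end{align*}
Fourier inversion, (\ref{trunc}) and (\ref{hD}) yield
$$h(a)=\pi^{-g}\sum_{x=1}^{p-1}u(x)
\Bigl(W\Bigl(\frac{ax}{M}\Bigr)-\nu\,W\Bigl(\frac{ax}{\nu M}\Bigr)\Bigr)
+O(p^{g/2-1}).$$
By (\ref{u}), we obtain $h(a)\ll p^{g/2-1/4}$.

\item[$\bullet$] {\it Step 4: The support of $\widehat h$.}

Let $n_0$ be the least integer with $b(n_0)\ne0$. As $\mathcal{B}$ is finite,
$n_0\ll1$ and $|b(n_0)|\gg1$. By (\ref{trunc}) and (\ref{u}),
\begin{align*}
\sum_{\psi\in\Psi}\psi(n_0)D(\psi,1)
&=\frac{p-1}2\bigl(u(n_0)+(-1)^{\varepsilon+1}u(p-n_0)\bigr)+O(p^{1/4})\\
&=\frac{p-1}{2}\cdot\frac{b(n_0)}{n_0}+O(p^{1/4}).
\end{align*}
With (\ref{second}), the Cauchy-Schwarz inequality shows that $D(\psi,1)\ne0$
for $\gg p$ characters $\psi\in\Psi$. Since $\nu>1$, the other factors in
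(\ref{hD}) do not vanish.
\end{itemize}

These four steps prove the following statement.

\begin{prop} $-$ \label{est}
There are $A,\beta>0$, independent of $p$, such that
$$\sum_{a\in\F_p^\times}h(a)^2\le A\,p^g,\qquad
\max_{a\in\F_p^\times}|h(a)|\le A\,p^{g/2-1/4},$$
and such that $\widehat h(\psi)\ne0$ for at least $\beta(p-1)$ complex
characters $\psi$.
\end{prop}

\section{Estimation of the valuations of the branches}

Let $e:=\lceil g/2\rceil$ and $m:=p^e$, so that $m\ge p^{g/2}$. Let $A$ and
$\beta$ be as in Proposition \ref{est}, and let $\eta$ and $\kappa$ be the
constants attached to them by Proposition \ref{flat}. As soon as
$Ap^{-1/4}\le\eta$, the function $h$ satisfies the three hypotheses of
Proposition \ref{flat}. The ideal $I$ that it generates in
$(\Z/m\Z)[\F_p^\times]$ thus has at least $\exp(\kappa(p-1))$ elements.

The characters $\omega^i$, $0\le i\le p-2$, identify this group ring with
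$(\Z/m\Z)^{p-1}$. Let $r$ be the number of $i$ with
$v_p(\widehat h(\omega^i))<e$. Then $I$ has at most $m^r$ elements, and so
$$r\ge\frac{\kappa\,(p-1)}{e\log p}.$$

We discard $i=0$ and $i=p-2$. For each of the remaining $i$ counted by $r$, we
put $k=i+1$, so that $2\le k\le p-2$. As $\widehat h(\omega^i)\ne0$, Lemma
\ref{integral} gives $k\equiv\varepsilon\pmod2$. By (\ref{hhat}),
$$\widehat h(\omega^{k-1})=(1-\nu\,\omega^{k-1}(\nu))\,F_k(0).$$
The first factor lies in $\Z_p$, whence $v_p(F_k(0))\le e-1<g/2$. We have
proved the following Theorem.

\begin{thm} $-$ \label{T}
Let $L$ be a totally real field of degree $g$. Let $\varphi$ be an
integer-valued function on a narrow ray class group of $L$ which is a
combination of totally even characters ($\varepsilon=0$) or of totally odd
characters ($\varepsilon=1$). Assume that $Z(\varphi,s)$ is not identically
zero. Then there are $c>0$ and $p_0$ such that, for every prime $p\ge p_0$, at
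least $c\,p/\log p$ integers $k\equiv\varepsilon\pmod2$ with $2\le k\le p-2$
satisfy
$$\mu(F_k)\le v_p(F_k(0))<g/2 .$$
\end{thm}

For $g=2$, this says that $F_k(0)$ is a unit. Lemma \ref{kummer} then gives the
following.

\begin{coro} $-$ \label{C1}
Suppose that $L$ is real quadratic. For every prime $p\ge p_0$, at least
$c\,p/\log p$ integers $k\equiv\varepsilon\pmod 2$ with $2\le k\le p-2$ satisfy
$$Z(\varphi,1-k)\in\Z_p^\times\qquad\text{and}\qquad\mu(F_k)=\lambda(F_k)=0 .$$
\end{coro}

\begin{coro} $-$ \label{C2}
Let $L$ be a real quadratic field. Each of the following assertions holds, for
every large prime $p$, for at least $c\,p/\log p$ integers $k<p$. The constant
$c>0$ depends only on the fields and the class involved.
\begin{itemize}
\item[a)] $k$ is even, $\zeta_L(1-k)\in\Z_p^\times$, and $K_{2k-2}(\OO_L)$ has
no $p$-torsion.
\item[b)] $k$ is even and $\zeta(\mathcal{A},1-k)\in\Z_p^\times$, where
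$\mathcal{A}$ is a given narrow ray class of $L$.
\item[c)] $(\zeta_K/\zeta_L)(1-k)\in\Z_p^\times$, where $K/L$ is a given
quadratic extension, totally real or CM.
\item[d)] $(\zeta_K/\zeta_\Q)(1-k)\in\Z_p^\times$, where $K$ is a given
non-Galois totally real cubic field.
\end{itemize}
\end{coro}

\begin{dem}
a) Take $\ff=\OO_L$ and $\varphi=1$. For $k$ even and $p$ odd, the order of
$K_{2k-2}(\OO_L)$ has the same $p$-adic valuation as
$\#H^0(L,\Q_p/\Z_p(k))\cdot\zeta_L(1-k)$. This follows from the theorems of
Wiles and of Rost and Voevodsky (cf.\ \cite[Ch.\ VI, \S8]{we}). The group $H^0$
is trivial, because $p$ is unramified in $L$ and $p-1$ does not divide $k$.

b) Let $\varphi$ be the sum of the translates of the characteristic function of
$\mathcal{A}$ by the four elements of the group of signs $\{\pm1\}^2$, which
maps to $\mathcal{C}$. If $k\ge2$ is even, the $L$-function of a character that
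is not totally even vanishes at $1-k$. Hence
$Z(\varphi,1-k)=4\,\zeta(\mathcal{A},1-k)$.

c) Take for $\varphi$ the quadratic character of $K/L$, and for $\ff$ its
conductor.

d) Take $L=\Q(\sqrt{d_K})$. Let $\chi$ be a non-trivial character of the cyclic
cubic extension $KL/L$, and let $\ff$ be its conductor. Then
$\zeta_K/\zeta_\Q=L(\chi,\cdot)=L(\overline\chi,\cdot)$, and we take
$\varphi=\chi+\overline\chi$.
\end{dem}

We come back to the Eisenstein classes, with $g=2$. Let $\fa$ be a non-zero
integral ideal, $\fa^\vee$ its dual for the trace, and $N\ge3$ an integer. Let
$b'\in N^{-1}\fa^\vee$ and $b\in N^{-1}\fa\setminus\fa$, and assume that the
ideal $\fb:=Nb\fa^{-1}$ is prime to $N$. These data define a torsion section
$x_{b',b}$ of the Hilbert-Blumenthal family of level $N$, and Eisenstein
classes $\Eis^l_{x_{b',b}}$. Let $U$ be the group of units congruent to $1$
modulo $N$. For even $k\ge6$, \cite[Théorème 5.2]{b} states that
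\begin{equation}\label{blot}
\Res_\infty^{2k-4}\bigl(\Eis^{2k-4}_{x_{b',b}}\bigr)
=\frac{4k\,N^2\,((k-1)!)^2}{(2k-4)!\;\NN\fa^{2}\,\sqrt{d_L}\,(2\pi i)^{2k}}
\sum_{y\in(\fa^\vee\setminus\{0\})/U}
\frac{e^{2\pi i\,\mathrm{Tr}(by)}}{\mathrm{N}(y)^k}.
\end{equation}

\begin{coro} $-$ \label{C3}
There is $c>0$ such that, for every large prime $p$, at least $c\,p/\log p$
even integers $k$ with $6\le k<p$ satisfy
$$(2k-4)!\;\Res_\infty^{2k-4}\bigl(\Eis^{2k-4}_{x_{b',b}}\bigr)
\in\Z_p^\times .$$
\end{coro}

\begin{dem}
Let $\ff=N\OO_L$. Let $\varphi$ be the characteristic function of the ray class
of $\fb$ modulo $\ff$, with no sign condition; it is a combination of totally
even characters. The map $x\mapsto Nx\fa^{-1}$ is a bijection from $(b+\fa)/U$
onto the set of integral ideals of this class. Hence
$$\xi(s):=\sum_{x\in(b+\fa)/U}|\mathrm{N}(x)|^{-s}
=(N^2/\NN\fa)^s\,Z(\varphi,s).$$
For even $k\geq 2$, Hecke's functional equation reads
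$$\xi(1-k)=\frac{4\,((k-1)!)^2}{\NN\fa\,\sqrt{d_L}\,(2\pi i)^{2k}}
\sum_{y\in(\fa^\vee\setminus\{0\})/U}
\frac{e^{2\pi i\,\mathrm{Tr}(by)}}{\mathrm{N}(y)^k}.$$
Comparing with (\ref{blot}), we find
$$(2k-4)!\;\Res_\infty^{2k-4}\bigl(\Eis^{2k-4}_{x_{b',b}}\bigr)
=k\,(\NN\fa/N^2)^{k-2}\,Z(\varphi,1-k).$$
It remains to apply Corollary \ref{C1}.
\end{dem}

\begin{rema} $-$
The loss of a factor $\log p$ arises because Proposition \ref{flat} produces
$\exp(\kappa(p-1))$ residue classes, while a single branch can account for a
factor $m$ in this count. For $g\ge3$, Theorem \ref{T} bounds $\mu(F_k)$ but
does not show that it vanishes.
\end{rema}

\end{document}
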